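\documentclass[a4paper,10pt]{amsart}

\usepackage{amsmath,amssymb,amsthm,a4wide}

\newtheorem*{thm}{Theorem}
\newtheorem{theorem}{Theorem}
\newtheorem*{lemma}{Lemma}

\title{Lower bounds on nodal sets of eigenfunctions\\ via the Harnack inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We give a short, elementary proof that the nodal set of a Laplacian eigenfunction on a closed $n$-dimensional manifold has measure $\gtrsim \lambda^{(3-n)/4}$. It uses two classical properties of harmonic functions, the Harnack inequality and the monotonicity of the frequency, and needs neither a parametrix nor $L^p$ bounds for eigenfunctions. The same argument yields Logunov's sharp bound $\lambda^{1/2}$.
\end{abstract}

\maketitle

\section{Introduction}
Let $(M,g)$ be a smooth, compact, connected Riemannian manifold of dimension $n$ with empty boundary, and let $u \not\equiv 0$ be a real solution of
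$$ -\Delta_g u = \lambda u, \qquad \lambda > 0.$$
We are concerned with lower bounds for the size of
$$ Z = \{x \in M : u(x) = 0\}.$$
Yau \cite{yau} predicted the order $\lambda^{1/2}$. The lower bound of this order was established for surfaces by Br\"uning \cite{b} and Yau, and for analytic metrics by Donnelly \& Fefferman \cite{df}. For smooth metrics in higher dimensions, Sogge \& Zelditch \cite{sz1} obtained $\lambda^{(7-3n)/8}$, and Colding \& Minicozzi \cite{cm} proved the following.

\begin{thm} The nodal set obeys
$$ \mathcal{H}^{n-1}(Z) \gtrsim \lambda^{\frac{3-n}{4}}.$$
\end{thm}

Further proofs are due to Hezari \& Sogge \cite{hs}, to Sogge \& Zelditch \cite{sz2}, and to Steinerberger \cite{st}, who uses the heat flow. All of them depend on a sharp estimate for the concentration of eigenfunctions. In \cite{cm} it is Sogge's $L^p$ bound. In \cite{st}, and in \cite{sz2}, the shortest of these papers, it is
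$$ \|\nabla u\|_{L^\infty(M)} \lesssim \lambda^{\frac{n+1}{4}} \|u\|_{L^1(M)}.$$
Once this inequality is granted, the deduction in \cite{sz2} takes a few lines. The difficulty lies in the inequality, which comes from a parametrix for the wave group and stationary phase \cite[\S 5.1]{so}.

Logunov \cite{l} later proved the sharp bound $\lambda^{1/2}$ by a multiscale argument, built on his theorem on the distribution of doubling indices \cite{l2}. Recently Wang \cite[Appendix A]{w} gave another proof of the underlying local statement (Nadirashvili's conjecture) for harmonic functions in Euclidean space. It uses holomorphic extension and a Remez inequality, and it does not treat variable coefficients.

The proof below uses none of these tools. It occupies Sections 3 and 4 and rests on two textbook facts about harmonic functions. We rederive the less familiar of the two in Section 5.

\section{Idea and statement of results}

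\subsection{The main idea.}
Around a zero at which $u$ has bounded growth, the nodal set is easily seen to have the expected size. It therefore suffices to bound the growth in one ball, namely the one where $Z$ is sparsest. That ball has no room for many disjoint small balls centred on $Z$, because each of them takes up its share of the measure. So $Z$ is \emph{thin} there: after rescaling, its $a$-neighbourhood has volume $\lesssim a$.

Suppose that $\log|u|$ climbs from $0$ to a large value $N$ in this ball, and walk along a ray in steps of length $\delta = e^{-\sqrt N}$. By the Harnack inequality, the steps away from $Z$ gain a total height of about $\log(1/\delta) = \sqrt N$ on a typical ray. Only boundedly many steps come close to $Z$. Each of these gains at most about $N/\log(1/\delta) = \sqrt N$, since the growth $N$ is shared among all scales above $\delta$ and the smallest scale gets the least. The average height is thus $\lesssim \sqrt N$. However, thinness also leaves a fairly large ball without zeros next to the highest point, and there the height is at least $N/2$. The two facts are incompatible.

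\subsection{Bounds on nodal sets.}
\begin{theorem} In every dimension,
$$ \mathcal{H}^{n-1}(Z) \gtrsim \lambda^{\frac12} \gtrsim \lambda^{\frac{3-n}{4}}.$$
\end{theorem}
The second inequality holds because $\lambda$ is at least the first positive eigenvalue $\lambda_1$.

\subsection{Thin nodal sets.}
Write $d(x)$ for the distance from $x$ to $Z$. Let $r_0 = c\lambda^{-1/2}$, where $c \leq 1$ depends only on $(M,g)$. We take $c$ so small that balls of radius $4c\lambda_1^{-1/2}$ carry normal coordinates in which $g$ is within a factor $2$ of the Euclidean metric.

\begin{theorem} Let $o \in Z$ and $0<r \leq r_0$, and suppose that
\begin{equation}\label{thin}
 \big|\{x \in B(o,r) : d(x) \leq ar\}\big| \leq \Lambda a r^n \qquad \text{for all } a > 0.
\end{equation}
Then $\sup_{B(o,r/2)}|u| \leq e^K \sup_{B(o,r/4)}|u|$, where $K$ depends only on $\Lambda$ and $(M,g)$.
\end{theorem}

Several ingredients are borrowed. Passing to a ball of almost minimal nodal density is Logunov's idea \cite[\S 7]{l}, and so is the control of doubling indices near a maximum point \cite[\S 4]{l}. The closest earlier argument is Wang's \cite{w}, which combines such a ball with a weighted maximum and with bounds for $\nabla \log|u|$ in terms of the nodal volume. What appears to be new is the direct proof of Theorem 2, which replaces the combinatorics of \cite{l} and the complex analysis of \cite{w}.

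Throughout, $|\cdot|$ applied to a set is its volume. The constants $C$ and those implied by $\lesssim$, $\sim$ and $O(\cdot)$ depend only on $(M,g)$, and in Section 4 also on $\Lambda$.

\section{Proof of Theorem 1}

\subsection{Definitions.}
We may assume $\mathcal{H}^{n-1}(Z) < \infty$, so that $u$ vanishes on no open set. The set $Z$ is nonempty because $\int_M u = 0$. Put
$$ w = \log|u|, \qquad m(x,s) = \sup_{B(x,s)} w, \qquad D(x,s) = m(x,2s) - m(x,s) \geq 0.$$
The number $D(x,s)$ is the \emph{doubling index}. As usual, we turn $u$ into a harmonic function on $M \times \mathbb{R}$ by setting
$$ h(x,\tau) = u(x)e^{\sqrt\lambda\,\tau}.$$

\subsection{Two classical facts.}
The first is the differential form of the Harnack inequality \cite{cy}: if $f$ is positive and harmonic on a ball of radius $R \leq \operatorname{diam} M$ in $M \times \mathbb{R}$, then $|\nabla \log f| \lesssim 1/R$ at its centre. Taking $f = |h|$ on the ball of radius $d(x)$ about $(x,0)$, we find
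\begin{equation}\label{harnack}
 \sqrt\lambda + |\nabla w(x)| \lesssim \frac{1}{d(x)} \qquad \text{for } x \notin Z.
\end{equation}
The second is the almost monotonicity of the doubling index,
\begin{equation}\label{mono}
 D(x,s) \lesssim 1 + D(x,R) \qquad \text{for } 0 < 2s \leq R \leq r_0,
\end{equation}
which is the frequency monotonicity of Garofalo \& Lin \cite{gl} applied to $h$ (see \S 5.1). Inequality \eqref{mono} and the gradient bound in \eqref{harnack} are unaffected by rescaling the metric.

\subsection{A lemma on bounded growth.}
The following is well known; compare \cite[Lemma 2.1]{lps}.
\begin{lemma} If $z \in Z$, $r \leq r_0$ and $D(z,r) \leq K$, then
$$ \mathcal{H}^{n-1}(Z \cap B(z,2r)) \gtrsim (e^{-K}r)^{n-1}.$$
\end{lemma}
\begin{proof}
Rescale so that $r = 1$ (hence $\lambda \leq 1$) and $\sup_{B(z,1)}|u| = 1$. Let $S = \sup_{B(z,3/2)} u \geq 0$. The harmonic function $e^2S - h$ is nonnegative on the ball of radius $3/2$ about $(z,0)$ and equals $e^2 S$ at the centre. The Harnack inequality gives $-u \lesssim S$ on $B(z,1)$, and so $S \gtrsim 1$. The same applies to $-u$. The gradient bound for the positive function $e^{K+2} + h$ gives $|\nabla u| \lesssim e^K$ on $B(z,7/4)$.

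In normal coordinates, $B(z,2)$ therefore contains two balls of the same radius $\sim e^{-K}$ on which $u$ has opposite signs. Every segment from one to the other meets $Z$. The projection of $Z \cap B(z,2)$ along the line through their centres thus contains an $(n-1)$-dimensional disc of radius $\sim e^{-K}$, and projections do not increase Hausdorff measure.
\end{proof}

\subsection{Conclusion.}
We now deduce Theorem 1 from Theorem 2. Let
$$ \Theta = \inf \left\{ r^{1-n}\,\mathcal{H}^{n-1}(Z \cap B(z,r)) : z \in Z,\ 0 < r \leq r_0 \right\} < \infty.$$
The continuous function $D(\cdot,r_0)$ is bounded on $M$. By \eqref{mono}, the numbers $D(z,r/2)$ with $r \leq r_0$ have a bound depending on $u$, and the Lemma shows that $\Theta > 0$. Choose $o \in Z$ and $r \leq r_0/2$ with
\begin{equation}\label{min}
 \mathcal{H}^{n-1}(Z \cap B(o,2r)) \leq 2\Theta\,(2r)^{n-1}.
\end{equation}

For $0<a \leq 1/2$, take a maximal family of disjoint balls $B(z_i,ar)$ with $z_i \in Z \cap B(o,3r/2)$. They lie in $B(o,2r)$, and each contains nodal measure at least $\Theta (ar)^{n-1}$. By \eqref{min} there are at most $2^n a^{1-n}$ of them; note that $\Theta$ has cancelled. The balls $B(z_i,3ar)$ cover the set in \eqref{thin}, which therefore has volume $\lesssim ar^n$. For $a > 1/2$ this bound is trivial.

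So \eqref{thin} holds with $\Lambda \lesssim 1$, and Theorem 2 gives $D(o,r/4) \lesssim 1$. By the Lemma, the left side of \eqref{min} is $\gtrsim r^{n-1}$. Hence $\Theta \gtrsim 1$.

Finally, take a maximal family of disjoint balls of radius $r_0$ centred on $Z$. By \eqref{harnack} we have $d \lesssim r_0$ everywhere, so the concentric balls of radius $Cr_0$ cover $M$. The family thus has $\gtrsim r_0^{-n}$ members, and
$$ \mathcal{H}^{n-1}(Z) \gtrsim r_0^{-n}\cdot \Theta\, r_0^{n-1} \gtrsim \lambda^{\frac12}. \qquad \qed $$

\section{Thin nodal sets}

\begin{proof}[Proof of Theorem 2]
Rescale so that $r = 1$, and normalize $u$ by $m(o,1/4) = 0$. We use normal coordinates at $o$, so that $|x|$ is the distance to $o$, and write $B_s = B(o,s)$. The task is to bound $w$ from above on $B_{1/2}$.

Let $p = 8n^2$. If $(1-|x|)^p w(x) \leq 1$ on $B_1$, we are done. Otherwise this function attains its maximum at some $x_* \in B_1$. Put
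$$ N = w(x_*), \qquad t = N^{-1/p} < 1 - |x_*|.$$
Since $w \leq 2^pN$ on $B_{1/2}$, it is enough to bound $N$. We may therefore assume that $N$ is large and $t$ is small. The choice of $x_*$ gives
\begin{equation}\label{top}
 w \leq N\left(1 - \frac at\right)^{-p} \leq N\left(1 + \frac{Ca}{t}\right) \quad \text{on } B_{|x_*| + a}, \qquad 0 \leq a \leq \frac t2.
\end{equation}
Now set
$$ \delta = e^{-\sqrt N}, \qquad \Omega = B_{|x_*| + t/4}, \qquad G(x) = \max\{m(x,\delta),0\}.$$
We will bound $N$ by showing that
$$ N^{5/8} \lesssim \int_\Omega G \lesssim N^{1/2}.$$

\medskip
\textit{The lower bound.} Let $\rho = t^{2n+1}$. The ball $B(x_*,t^2)$ has volume $\sim t^{2n}$, which exceeds $2\Lambda\rho$. By \eqref{thin}, it contains a point $y$ with $d(y) > 2\rho$. We have $m(y,t^2) \geq N$, while \eqref{top} with $a = 5t^2$ gives $m(y,4t^2) \leq N + CtN$. Hence $D(y,2t^2) \lesssim tN$. As $tN \geq 1$, \eqref{mono} yields
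$$ D(y,s) \lesssim tN \qquad \text{for all } s \leq t^2.$$
Summing over the $O(\log(1/t))$ radii $s = \rho, 2\rho, 4\rho, \dots$ that do not exceed $t^2$, we get
$$ m(y,\rho) \geq N - CNt\log(1/t).$$
By \eqref{harnack}, $w$ oscillates by $O(1)$ on $B(y,\rho)$. So $G \geq w \geq N/2$ on this ball, which lies in $\Omega$, and
$$ \int_\Omega G \gtrsim N\rho^n \geq N t^{3n^2} = N^{5/8}.$$

\medskip
\textit{The upper bound.} We first estimate a single step. If $x \in \Omega$ and $x'$ is within distance $\delta$ of $x$, we claim that
\begin{equation}\label{step}
 G(x') \leq G(x) + C\psi(x), \qquad \text{where} \quad \psi(x) = \begin{cases} \delta/d(x) & \text{if } d(x) > 4\delta,\\ \sqrt N & \text{if } d(x) \leq 4\delta. \end{cases}
\end{equation}
We may assume $G(x') > 0$. Then $0 < G(x') \leq m(x,2\delta) \leq G(x) + D(x,\delta)$, and it suffices to show $D(x,\delta) \lesssim \psi(x)$. If $d(x) > 4\delta$, this follows from \eqref{harnack}. If not, consider the numbers $D(x,2^j\delta)$ with $j \geq 1$ and $2^{j+1}\delta \leq t/4$. There are $\gtrsim \sqrt N$ of them. By \eqref{top} and $m(x,2\delta) > 0$, their sum is at most
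$$ m(x,t/4) - m(x,2\delta) \lesssim N.$$
One of them is therefore $\lesssim \sqrt N$, and \eqref{mono} gives $D(x,\delta) \lesssim \sqrt N$. This proves \eqref{step}.

Next we integrate $\psi$ using \eqref{thin}. The set $\{d \leq 4\delta\}$ contributes at most $4\Lambda\delta\sqrt N$. Each shell $\{2^j\delta < d \leq 2^{j+1}\delta\}$ with $j \geq 2$ contributes at most $2\Lambda\delta$. Only $O(\sqrt N)$ shells meet $\Omega$, because $d \leq 1$ there. Thus
$$ \int_\Omega \psi \lesssim \delta\sqrt N.$$

Given $x \in \Omega$, walk towards $o$ through the points $(1-j\delta)x$, where $0 \leq j \leq J = \lceil 7/(8\delta) \rceil$. The last point lies in $B_{1/8}$, where $G = 0$ by our normalization. Adding up \eqref{step},
$$ G(x) \lesssim \sum_{j=1}^{J} \psi\big((1-j\delta)x\big).$$
All the factors $1 - j\delta$ lie in $[1/10,1]$, so these dilations map $\Omega$ into itself with Jacobian $\sim 1$. Integrating over $x$ gives
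\[ \int_\Omega G \lesssim J \int_\Omega \psi \lesssim \sqrt N. \qedhere \]
\end{proof}

\section{Comments}

\subsection{The monotonicity formula.}
To show that \eqref{mono} conceals no difficulty, we recall its standard proof. Let $\widetilde B_s$, $s \leq 3r_0$, be the ball about $(x,0)$ in $M \times \mathbb{R}$, and let $\varrho$ be the distance to its centre. Put
$$ H(s) = \int_{\partial \widetilde B_s} h^2, \qquad I(s) = \int_{\widetilde B_s} |\nabla h|^2 = \int_{\partial \widetilde B_s} h\,\partial_\varrho h, \qquad \beta(s) = \frac{sI(s)}{H(s)}.$$
These are positive, since $h$ is constant on no ball. The field $V = \varrho\nabla\varrho$ satisfies $\nabla V = \mathrm{Id} + O(\varrho)$. The divergence theorem, applied to $h^2V$ and to $|\nabla h|^2V - 2\langle V,\nabla h\rangle\nabla h$, gives
$$ H' = 2I + \Big(\frac ns + O(1)\Big)H, \qquad I' = 2\int_{\partial \widetilde B_s} (\partial_\varrho h)^2 + \Big(\frac{n-1}{s} + O(1)\Big)I.$$
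By Cauchy--Schwarz, $(\log\beta)' \geq -C$, and so $\beta(s) \lesssim \beta(s')$ for $s \leq s'$.

The function $\ell(s) = \frac12\log(s^{-n}H(s))$ satisfies $\ell' = \beta/s + O(1)$. For $s \leq 2r_0$ we also have
$$ \ell(s) - C \leq m(x,s) \leq \ell(3s/2) + C.$$
The first inequality holds because $\sqrt\lambda\, r_0 \leq 1$. The second follows from $\ell' \geq -C$ and the mean value inequality, which bounds $\sup_{\widetilde B_s} h^2$ by a multiple of the average of $h^2$ over $\widetilde B_{3s/2}$. Hence, for $2s \leq R \leq r_0$,
\begin{align*}
 D(x,s) &\leq \ell(3s) - \ell(s) + C \lesssim 1 + \beta(3R/2)\\
 &\lesssim C + \ell(2R) - \ell(3R/2) \lesssim 1 + D(x,R).
\end{align*}

\subsection{Why the exponent improves.}
The bound $\lambda^{(3-n)/4}$ arises from counting nodal measure only where $|u|$ is large, and for certain spherical harmonics that region is small. The argument above never compares the sizes of $u$ at distant points. It shows that $\mathcal{H}^{n-1}(Z \cap B(z,r)) \gtrsim r^{n-1}$ at every zero $z$ and for every $r \leq r_0$, however small $u$ is nearby.

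\end{document}
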